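# Moments of Dirichlet L-functions of any fixed order over $\mathbb F_q(T)$, with error exponent 3/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every order $\ell\ge2$, every $m$, and every fixed odd $q$ prime to $\ell$ that is large in terms of $\ell,m,\varepsilon$, we evaluate the $m$-th shifted moment of Dirichlet $L$-functions of order $\ell$ and conductor degree $n$ with error $O(q^{(3/4+\varepsilon)n})$. The main term is the one conjectured by Conrey, Farmer, Keating, Rubinstein and Snaith. The exponent $3/4$ cannot be lowered in general. For the non-Kummer cubic family we obtain an explicit secondary term of size $q^{5n/6}$ in every moment.

## 1. Introduction

### 1.1 The families

Let $q$ be an odd prime power prime to $\ell$, and put $\mathbb F=\mathbb F_q$. Fix an isomorphism $\iota:\mu_\ell(\overline{\mathbb F})\to\mu_\ell(\mathbb C)$. For a finite field $K\supset\mu_\ell$ put $\omega_K(z)=\iota(z^{(|K|-1)/\ell})$.

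Fix a nonempty set $J\subset(\mathbb Z/\ell)^\times$ with $qJ=J$. Let $\mathcal F(n)$ be the set of characters $\chi=\prod_{P\mid\mathfrak f}\chi_P$, where $\mathfrak f\in\mathbb F[T]$ is monic and squarefree of degree $n$, and
$$\chi_P(N)=\omega_{\mathbb F(z)}(N(z))^c\quad\text{for a root $z$ of $P$ and some }c\in J.$$
This includes:

- the quadratic characters;
- the $\ell$-th power residue symbols of squarefree modulus, when $q\equiv1\bmod\ell$ and $J=\{1\}$;
- all primitive characters of prime order $\ell$, when $J=(\mathbb Z/\ell)^\times$.

For $\ell=3$ and $q\equiv2\bmod3$ it is the non-Kummer family of [DFL22, H], with $n=g+2$.

Write $L(x,\chi)=\sum_{N\text{ monic}}\chi(N)x^{\deg N}$, so that the central point is $x=q^{-1/2}$. For signs $a_1,\dots,a_m=\pm1$ and $n\ge1$ put
$$M_n(y)=\sum_{\chi\in\mathcal F(n)}\prod_{i=1}^mL(q^{-1/2}y_i,\chi^{a_i}).$$
Implied constants may depend on $q,\ell,m$.

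### 1.2 Previous results

The main terms were conjectured in [CFKRS, DGH, AK]. For $\ell=2$ and $m\ge3$, the next term is expected to have size $q^{3n/4}$ up to powers of $n$ [DGH, DT]. Diaconu [Di] proved this for $m=3$ and $q\equiv1\bmod4$. For large $m$ the relevant multiple Dirichlet series have infinite groups of functional equations, and their continuation is a known obstacle [SW].

For $\ell=2$, Bergström, Diaconu, Petersen and Westerland [BDPW], together with Miller, Patzt, Petersen and Randal-Williams [MPPRW], proved the conjecture for all moments when $q$ is large. Their error for the mean of the $k$-th power, with $n=2g+1$, is $O(4^{g(k+1)}q^{-g/34})$. This corresponds to the exponent $67/68$.

For $\ell\ge3$, the asymptotic formulas I know of concern the first two moments. David, Florea and Lalín [DFL22] evaluated the cubic first moment. Hong [H] isolated its term of size $q^{5n/6}$ in the non-Kummer case, with error exponent $23/28$. Second moments are treated by Goel and Ray [GR] and by Diaconu, Ion, Paşol and Popa [DIPP]. Upper bounds for higher cubic moments appear in [DFL21, DDM]. An extension of the method of [BDPW, MPPRW] to all orders is announced in [DIPP, §1.3].

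### 1.3 Results

Put $C=2^{m+1}|J|$. For $S\subset[m]=\{1,\dots,m\}$ put
$$y^S=\prod_{i\in S}y_i,\qquad s=s(S)=\sum_{i\in S}a_i,\qquad o_S=\text{the order of }-(-e^{2\pi i/\ell})^{s}.$$
For $\ell=2$ we always have $o_S=2$. For $\ell=3$ we have $o_S=2$ exactly when $6\mid s$, and $o_S=3$ exactly when $s\equiv\pm1\bmod 6$.

**Theorem 1.** *For each $S$ with $o_S\in\{2,3\}$ there is a one-variable polynomial $\Delta_S$, with $\Delta_S(0)=1$ and all roots of modulus $q^{-1/2-1/o_S}$, such that*
$$\prod_S\Delta_S(uy^S)\sum_{n\ge1}M_n(y)u^n=\sum_nE_n(y)u^n,\qquad E_n(y)\ll\Big(Cq^{3/4}\prod_i\max(1,|y_i|)\Big)^n.$$

To describe the main terms, put $(b_i,y_i')=(-a_i,1/y_i)$ for $i\in S$, and $(b_i,y_i')=(a_i,y_i)$ otherwise. Define
$$X(y,\chi)=\frac{L(q^{-1/2}y,\chi)}{L(q^{-1/2}/y,\bar\chi)},\qquad X_S(\chi)=\prod_{i\in S}X(y_i,\chi^{a_i}),$$
$$\mathcal D^{(r)}_{S,P}=\sum_{\substack{j\in\mathbb N^m\\ \sum b_ij_i\equiv r\ (\ell)}}\prod_i(q^{-1/2}y_i')^{j_i\deg P},\qquad R_{n,S}(y)=\sum_{\chi\in\mathcal F(n)}X_S(\chi)\prod_{P\nmid\mathfrak f}\mathcal D^{(0)}_{S,P}.$$
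Euler products are understood by meromorphic continuation from small $y'$. The $R_{n,S}$ are the terms of the recipe of [CFKRS]. Let $M_{n,S}(y)$ be minus the sum of the residues of $u^{-n-1}\sum_jM_j(y)u^j$ at the zeros of $\Delta_S(uy^S)$.

**Theorem 2.** *Let $q>C^4$. Uniformly for $|y_i|=1$,*
$$M_n(y)=\sum_{o_S=2}R_{n,S}(y)+\sum_{o_S=3}M_{n,S}(y)+O(C^nq^{3n/4}),$$
*where the second sum is omitted if $q<C^{12}$. Each sum is holomorphic near the torus $|y_i|=1$, and the second is $O(n^{O(1)}q^{5n/6})$.*

By [Di], the exponent $3/4$ cannot be lowered for $\ell=2$, $m=3$.

Put $\delta_P=(1+|J|/|P|)^{-1}$ if $\ell$ divides $|P|-1$, and $\delta_P=1$ otherwise.

**Corollary 3.**

*(a) If $\ell=2$ and $q>16^{k+1}$, then, with $Q_k$ the polynomial conjectured in [AK], normalized as in [MPPRW],*
$$q^{-2g-1}\sum_{\chi\in\mathcal F(2g+1)}L(q^{-1/2},\chi)^k=Q_k(2g+1)+O(4^{g(k+1)}q^{-g/2}).$$

*(b) If $\ell\ge3$ and $q>(2^{2k+1}|J|)^4$, then as $n\to\infty$ through multiples of the order of $q$ mod $\ell$, the mean of $|L(q^{-1/2},\chi)|^{2k}$ over $\mathcal F(n)$ is asymptotic to*
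$$n^{k^2}\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}\prod_P(1-|P|^{-1})^{k^2}\big(1+\delta_P(\mathcal D^{(0)}_{\emptyset,P}-1)\big).$$
*Here $y=1$ and there are $k$ signs of each kind.*

**Theorem 4.** *Let $\ell=3$, $q\equiv2\bmod3$, $q>C^{12}$, and let $n$ be even. Put $c_q=\lim|\mathcal F(n)|/q^n$. If $s\equiv\pm1\bmod6$, then*
$$M_{n,S}(y)=\frac{c_q}3q^{5n/6}\prod_{i\in S}y_i^{n-2}\frac{1-q^{-1/2}y_i}{1-q^{-1/2}/y_i}\sum_{\zeta^3=1}\zeta^{n/2}(1+q^{1/3}\zeta^2)\,\mathcal E_S(\zeta),$$
$$\mathcal E_S(\zeta)=\prod_P\Big(1+\delta_P\big(\mathcal D^{(0)}_{S,P}-1+\zeta^{\deg P}|P|^{-1/3}\mathcal D^{(-s)}_{S,P}\big)\Big).$$
*In particular, for every $k\ge1$ and $q>4^{12(k+1)}$,*
$$\sum_{\chi\in\mathcal F(n)}|L(q^{-1/2},\chi)|^{2k}=q^nP_k(n)+q^{5n/6}\sum_{\zeta^3=1}\zeta^{n/2}P_{k,\zeta}(n)+O(4^{(k+1)n}q^{3n/4}),$$
*with polynomials satisfying $\deg P_k=k^2$ and $\deg P_{k,\zeta}\le\deg P_{k,1}=k^2-1$.*

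For $m=1$ the secondary term agrees with Hong's. As in [MPPRW], $q$ must grow with the moment, so Hong's theorem for small $q$ is not covered.

### 1.4 Method

We modify the generating series at finitely many primes, by explicit factors that cancel the expected poles (§2). The new coefficients are traces on the cohomology of a sheaf (§3). We bound its weights (§4) and show by Morse theory that its cohomology vanishes in high degree (§5). No homological stability is used.

The use of sheaves on spaces of tuples of polynomials follows Sawin [Sa]. The Morse function was suggested by PBW bases of quantum shuffle algebras, through the dictionary of [ETW]. Formula (2.5) is modelled on Reineke's Harder–Narasimhan inversion [Re]. We use the trace formula, Deligne's theory of weights [De], and perverse sheaves [BBD], with coefficient field identified with $\mathbb C$.

## 2. A local factorization

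### 2.1 Gauss sums

Fix a nontrivial additive character $\psi$ of the prime field and extend it by the trace. For a character $\rho$ of $\mathbb F_Q^\times$, let $\tau(\rho)$ be its Gauss sum. Put $\tau^*(\rho)=\tau(\rho)$ for $\rho\ne1$, and $\tau^*(1)=-Q$.

For a character $\chi$ of $\mathbb F_Q[T]$ modulo $\mathfrak f$ of degree $n$, put $G(\chi)=\sum_{\deg Y<n}\chi(Y)\psi(Y_{n-1})$, where $Y_{n-1}$ is the coefficient of $T^{n-1}$. If $\mathfrak f$ is squarefree, then $Y_{n-1}=\sum_{\mathfrak f(z)=0}Y(z)/\mathfrak f'(z)$, so
$$G(\chi)=\chi(\mathfrak f')\prod_{P\mid\mathfrak f}\tau(\chi_P).\tag{2.1}$$
Let $\chi_\infty$ be the restriction of $\chi$ to constants. For primitive $\chi\ne1$, sorting $Y$ by its leading term shows that $L(x,\chi)$ has degree $n-1$ and leading coefficient
$$G(\chi)/\tau^*(\chi_\infty).\tag{2.2}$$

For the rest of §2 let $K=\mathbb F_Q$ with $Q\equiv1\bmod4\ell$. Put $\omega=\omega_K$ and let $\phi$ be the quadratic character. Both are trivial on $-1$.

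Write $\operatorname{Res}(F,Y)=\prod_{F(z)=0}Y(z)$. For monic $F$ of degree $n$, let $G_\rho(F)$ be the Gauss sum of $\rho(\operatorname{Res}(F,\cdot))$ modulo $F$. It vanishes unless $F$ is squarefree. The Hasse–Davenport relation and Pellet's formula give
$$G_\rho(F)=(-1)^n\mu(F)\tau(\rho)^n\rho(\operatorname{Res}(F,F')),\qquad(-1)^n\mu(F)=\phi(\operatorname{Res}(F,F')).\tag{2.3}$$

Series of the following kind go back to Hoffstein [Hof].

**Lemma 5.** *Let $\rho$ have order $o\ge2$, with $\rho(-1)=1$. For a character $\alpha$ of $K^\times$ put $\Psi_n(\alpha)=\sum\alpha(F(0))G_\rho(F)$, summed over monic $F$ of degree $n$ with $F(0)\ne0$. If $\alpha\notin\langle\rho\rangle$, then $\sum\Psi_n(\alpha)t^n=1$. If $\alpha=\rho^{1-j}$ with $1\le j\le o$, then*
$$\sum_n\Psi_n(\alpha)t^n=\frac{(1-v)(1-v+O_j)}{(1-Qv)(1-v/Q)},\tag{2.4}$$
*where $v=(Qt)^o$ and $O_j=(1-Q^{-1})\tau^*(\rho^j)(Qt)^j$. The numbers $\Psi'_n$ defined by*
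$$\sum_{i\le n}\Psi_i(\alpha)\Psi'_{n-i}(\alpha\rho^{2i})=1_{n=0}$$
*satisfy $|\Psi'_n|\le Q^{n+1/2}$.*

*Proof.* Let $n\ge1$. Open the Gauss sum and write $Y=bY_0$ with $Y_0$ monic. The function $F\mapsto\alpha(F(0))\rho(\operatorname{Res}(Y_0,F))$ is a character modulo $TY_0$, and $\deg TY_0\le n$. So the sum over $F$ vanishes unless this character is principal. That requires $\alpha=\rho^{1-j}$ and $Y_0=T^{j-1}W^o$, and the sum is then $Q^n\prod_{P\mid TW}(1-|P|^{-1})$.

By an Euler product,
$$c(v):=\sum_Wv^{\deg W}\prod_{P\mid TW}(1-|P|^{-1})=\frac{(1-Q^{-1})(1-v)}{(1-Qv)(1-v/Q)}.$$
The sum over $b$ is $\tau(\rho^n)$ if $\deg Y_0=n-1$, and $(Q-1)1_{o\mid n}$ otherwise. Hence the series equals
$$1+\tau^*(\rho^j)(Qt)^jc(v)+(Q-1)\frac{v\,c(v)}{1-v},$$
which simplifies to (2.4).

For $j=o$ the series is $(1-v)/(1-v/Q)$, and $\sum\Psi'_nt^n$ is its reciprocal. For $j<o$, the shift attached to $O_j$ replaces $j$ by $o-j$, and
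$$(1-v)^2-O_jO_{o-j}=(1-Qv)(1-v/Q).$$
So $\sum\Psi_n't^n=1-O_j/(1-v)$. The bound follows in both cases. ∎

### 2.2 The factors

Let $I=J\sqcup[m]$ be the set of *colours*, with variables $x_c$ for $c\in J$ and $x_i$ for $i\in[m]$. For $\gamma\in\mathbb N^I$, let $|\gamma|$ be the sum of its coordinates and put $\nu(\gamma)=\sum_{c\in J}\gamma_c$. Write $\mathbf 1_c,\mathbf 1_i,\mathbf 1_S$ for indicator vectors.

Let $\mathcal A$ be the associative algebra of series $f=\sum_\gamma f_\gamma(\lambda)x^\gamma$, whose coefficients are functions of $\lambda\in(\mathbb Z/\ell)^I$, with product
$$(f*g)_\gamma(\lambda)=\sum_{\gamma'+\gamma''=\gamma}f_{\gamma'}(\lambda)g_{\gamma''}(\lambda+\gamma').$$
Put $r=\sum_cc\lambda_c$ and $r'=\sum_ia_i\lambda_i$. Let $\omega_T(Y)=\omega(Y(0))$, and regard all its powers as characters modulo $T$. Define $Z\in\mathcal A$ by
$$Z(\lambda)=\sum_{(F_c)}\chi(T)^{r'}\prod_cx_c^{\deg F_c}\prod_iL(x_i,\chi^{a_i}\omega_T^{a_ir}),\qquad\chi=\prod_c\omega(\operatorname{Res}(F_c,\cdot))^c.$$
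The sum is over monic $F_c\in K[T]$ with $T\prod F_c$ squarefree.

A *label* is a pair $(c,S)$ with $c\in J$ and $o_S\ne1$. For a label put $B=\mathbf 1_c+\mathbf 1_S$ and
$$\theta(\gamma)=\sum_{i\in S}(\gamma_i-\nu(\gamma))-\sum_{i\notin S}\gamma_i-(\nu(\gamma)-\gamma_c).$$
Define
$$b=\sum_{p\ge0}(-1)^p\sum_{\substack{\gamma^1,\dots,\gamma^p\ne0\\ \theta(\gamma^1+\dots+\gamma^j)\ge0\ \text{for all }j}}(Z_{\gamma^1}x^{\gamma^1})*\dots*(Z_{\gamma^p}x^{\gamma^p}).\tag{2.5}$$
The character $\rho=\phi^{s-1}\omega^{cs}$ has order $o_S$. Put
$$\kappa=\tau(\rho)^{-1}\prod_{i\in S}\tau(\omega^{ca_i}),\qquad\eta(\lambda)=\prod_{i\in S}\tau^*(\omega^{a_ir}),\qquad\alpha_\lambda=\omega^{c(r'+s)+sr}.$$

**Lemma 6.** *We have $b^{-1}=Z_S*V$. Here $Z_S(\lambda)=\prod_{i\in S}\frac{1-x_i}{1-Qx_i}$ if $r=0$, $Z_S(\lambda)=1$ otherwise, and*
$$V(\lambda)=\sum_n\frac{\eta(\lambda)}{\eta(\lambda+nB)}\kappa^n\Psi_n(\alpha_\lambda)x^{nB}.$$
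*Moreover $|b_\gamma(\lambda)|\le Q^{|\gamma|/2+m+1}$.*

*Proof.* By induction on $|\gamma|$, $b$ is the unique element supported on $\theta\ge0$ for which $b*Z-1$ is supported on $\theta<0$.

The product $Z_S^{-1}*Z$ differs from $Z$ only when $r=0$. In that case the $i$-th $L$-function, for $i\in S$, is replaced by $(1-Q\chi^{a_i}(T)x_i)L(x_i,\chi^{a_i})$. So for every $r$ and every $i\in S$, the $i$-th factor is now a polynomial of degree $\sum_c\deg F_c$. Thus $Z_S^{-1}*Z$ is supported on $\theta\le0$, and its part with $\theta=0$ is supported on multiples of $B$.

At $nB$ only $F=F_c$, of degree $n$, occurs. By (2.1) and (2.2), the leading coefficient of the $i$-th factor is
$$G(\chi^{a_i})\,\chi^{a_i}(T)\,\omega(F(0))^{a_ir}\,\frac{\tau^*(\omega^{a_ir})}{\tau^*(\omega^{a_i(r+cn)})}.$$
By (2.3), $\prod_{i\in S}G(\chi^{a_i})=\kappa^nG_\rho(F)$. So the part with $\theta=0$ is $V$. Since $V^{-1}*Z_S^{-1}$ is supported on $\theta\ge0$, uniqueness shows that it equals $b$.

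Finally $\alpha_{\lambda+nB}=\alpha_\lambda\rho^{2n}$, so $V^{-1}$ is obtained from $V$ by replacing $\Psi$ with $\Psi'$. As $|\kappa|=Q^{(|S|-1)/2}$, its coefficients are at most $Q^{|\gamma|/2+(m+1)/2}$. Those of $Z_S^{-1}$ are at most $Q^{|\gamma|/2+m/2}$. Each coefficient of $b$ is a single product of one of each. ∎

## 3. The modified series and its sheaf

### 3.1 Coloured divisors

A coloured divisor $D$ is an $I$-tuple of monic polynomials over $\overline{\mathbb F}$. Its roots are *conductor points* if their colour lies in $J$, and *Dirichlet points* otherwise. Frobenius sends a point $z$ of colour $c\in J$ to $z^q$ with colour $c/q$, and it preserves the colours in $[m]$.

Rational divisors with $\prod_{c\in J}D_c$ squarefree correspond to tuples $(\chi;D_1,\dots,D_m)$. Put $\mathbb F'=\mathbb F(\mu_\ell)$ and
$$w(D)=\prod_i\chi^{a_i}(D_i)=\prod_{c\in J/\langle q\rangle}\prod_i\omega_{\mathbb F'}(\operatorname{Res}(D_c,D_i))^{ca_i}.$$
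Put $w(D)=0$ for other rational $D$. In global series we set $x_c=u$ and $x_i=q^{-1/2}y_i$. Then
$$\mathcal M:=\sum_Dw(D)x^{\deg D}=\prod_i(1-qx_i)^{-1}+\sum_{n\ge1}M_n(y)u^n.$$

Choose a large $d$ with $Q=q^d\equiv1\bmod4\ell$. For each label choose two primes $P$ of degree $d$, all distinct, and a root $t_P$ of each. If $t_P$ has label $(c,S)$, give $t_P^{q^j}$ the label $(c/q^j,S)$. Let $\Sigma$ be the set of all these roots, called *punctures*. Each $t\in\Sigma$ has a linear form $\theta_t$, and each $P$ has a factor $b_P$.

A *state* is a tuple $\lambda=(\lambda_P)$ with $\lambda_P\in(\mathbb Z/\ell)^I$. Let $E_\lambda$ be a rational divisor supported on $\Sigma$ with multiplicity congruent to $\lambda_P$ at $t_P$. Define $w^\circ$ like $w$, but omit from the resultants the factors $z-z'$ with $z=z'\in\Sigma$, and require squarefreeness only off $\Sigma$. Put
$$Z^\circ(\lambda)=\sum_{D\text{ disjoint from }\Sigma}w^\circ(D+E_\lambda)x^{\deg D}.$$
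For each $P$, the algebra $\mathcal A$ acts on series-valued functions $\Xi$ of the state by
$$(f^{(P)}\Xi)(\lambda)=\sum_\gamma f_\gamma(\lambda_P)x^{d\gamma}\,\Xi(\lambda+\gamma\text{ at }P).$$
These actions commute. The modified series is
$$\mathcal T=\prod_Pb_P^{(P)}Z^\circ.\tag{3.1}$$

Everything can be repeated over $\mathbb F_{q^e}$ for $e\equiv1\bmod2d$, with the same punctures. Call a series depending on such $e$ *small* if there is a constant $c_1$ for which its coefficient of $u^n\prod x_i^{n_i}$ is
$$O_{n,n_1,\dots,n_m}\big(q^{e(3n/4+\sum n_i/2+c_1)}\big)\quad\text{as }e\to\infty.$$
Small series form a ring.

**Proposition 7.** *Each $\mathcal T(\lambda)$ is small.*

The proof occupies the rest of §3 and §§4–5.

### 3.2 The sheaf

Fix $\lambda$ and a Frobenius-invariant $\beta\in\mathbb N^I$. Until the end of §5 put $N=|\beta|$. Colour the set $[N]$ according to $\beta$, and identify a subset $A\subset[N]$ with its vector of colour counts when convenient. Let $S_\beta$ be the group of colour-preserving permutations. Then $\mathrm{Div}_\beta=\mathbb A^N/S_\beta$ parametrizes divisors of degree $\beta$.

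On the locus where it is nonzero, $D\mapsto w^\circ(D+E_\lambda)$ is the trace function of a rank one sheaf. It is obtained by pulling back Lang character sheaves on $\operatorname{Res}_{\mathbb F'/\mathbb F}\mathbb G_m$ along the resultants, and geometrically it is a product of Kummer sheaves. Let $\mathcal L$ be its pullback to $Y=(\mathbb A^1\setminus\Sigma)^N$, extended by zero across the *diagonals*. These are the hyperplanes $z_a=z_{a'}$ in which at least one of $a,a'$ is a conductor point. As they form a divisor, $\mathcal L[N]$ is perverse.

For each $t\in\Sigma$, blow up the loci $\{z_a=t\text{ for }a\in A\}$ in $(\mathbb P^1)^N$ in order of decreasing $|A|$, as in the construction of Losev–Manin spaces. Call the result $\overline{\mathcal X}$, and let $\mathcal X$ be the part over $\mathbb A^N$. The boundary $\mathcal X\setminus Y$ is a normal crossings divisor with components $\partial_{t,A}$.

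A point of $\mathcal X$ determines, for each $t$, a chain $A_1\subsetneq\dots\subsetneq A_p=\{a:z_a=t\}$. For $a$ in the *level* $A_j\setminus A_{j-1}$, local coordinates are given by
$$z_a-t=w_a\sigma_j\sigma_{j+1}\cdots\sigma_p.$$
Here $\sigma_j$ is an equation of $\partial_{t,A_j}$, and the $w_a$ are units, one per level being normalized to $1$.

The difference of two points in distinct levels is a monomial in the $\sigma_j$ times a unit. Within a level it is a monomial times $w_a-w_{a'}$. This gives the following **local model**: up to a lisse twist of rank one, $\mathcal L$ is the external product of Kummer sheaves in the $\sigma_j$ and a sheaf in the remaining coordinates.

Let $\mathcal U\subset\mathcal X$ be the complement of the $\partial_{t,A}$ with $\theta_t(A)<0$. With $j:Y\to\mathcal U$, let $\mathcal K$ be $Rj_*\mathcal L$ extended by zero. Let $\mathcal P$ be the $S_\beta$-invariant part of its direct image on $\mathrm{Div}_\beta$.

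These constructions descend to $\mathbb F$ after twisting Frobenius by a permutation of $[N]$ that induces its action on colours. The complex $\mathcal P$ is independent of that choice.

**Lemma 8.** *Let $D$ be rational, with multiplicity $\gamma_P$ at $t_P$ and with part $D_0$ off $\Sigma$. Then*
$$\operatorname{tr}(\mathrm{Fr}_D,\mathcal P)=w^\circ(D_0+E_{\lambda+\gamma})\prod_P(b_P)_{\gamma_P}(\lambda_P).$$
*The corresponding formula holds over every finite extension of $\mathbb F$.*

*Proof.* By the local model, the stalk of $Rj_*\mathcal L$ at a point of $\mathcal U$ is the cohomology of the normal torus, with coordinates $\sigma_j$. The coefficients are the Kummer sheaf obtained by replacing each difference by its leading term.

This torus is a product of Weil restrictions of $\mathbb G_m$, one for each Frobenius orbit of levels. On each factor, the trace on cohomology is minus the sum of the trace function. Indeed both vanish for a geometrically nontrivial Kummer sheaf, and for the constant sheaf they are $1-Q$ and $Q-1$.

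Points of the normal tori record the leading coefficients of the $z_a-t$. Averaging the trace formula over $S_\beta$ therefore gives a sum over Frobenius-stable unordered configurations. Such a configuration consists, for each $P$, of a sequence of nonzero coloured divisors on $\mathbb G_m$ over $\mathbb F(t_P)$. The partial sums of their degrees satisfy $\theta\ge0$, and each divisor in the sequence carries a sign $-1$.

The leading terms factor as follows. A point in a given level sees the lower levels, and the part of $E_\lambda$ at that puncture, as lying at $0$. These pairs, with the pairs inside the level, give the summand of $Z$ at the state shifted by the lower levels. All remaining pairs give $w^\circ(D_0+E_{\lambda+\gamma})$. Summing gives (2.5). ∎

Consequently
$$\mathcal T(\lambda)=\sum_\beta\operatorname{tr}\big(\mathrm{Fr},R\Gamma_c(\mathrm{Div}_{\beta,\overline{\mathbb F}},\mathcal P)\big)x^\beta.\tag{3.2}$$

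## 4. Weights

**Lemma 9.** *$\mathcal P[N]$ is perverse.*

*Proof.* Put $\tilde\theta_t(\gamma)=(N+m+2)\theta_t(\gamma)+|\gamma|$. On nonempty subsets of $[N]$ it is positive when $\theta_t\ge0$ and negative otherwise.

It suffices to treat the direct image of $\mathcal K$ on $\mathbb A^N$ near a geometric point $z^0$. Put
$$g=\prod_{(a,t):\,z^0_a=t}(z_a-t)^{-\tilde\theta_t(\{a\})}.$$
For $W=\mathcal X$ or $\mathbb A^N$, let $\mathcal G_W$ be the extension by zero of $\mathcal L$ along the graph $Y\to W\times\mathbb G_m$ of $g$. Let
$$\Phi_W=R\mathrm{pr}_{W*}\,Rj_{\infty*}\,j_{0!}\,\mathcal G_W,$$
where $j_0$ and $j_\infty$ add the points $0$ and $\infty$ to $\mathbb G_m$.

This is a relative form of Deligne's fibre functor [Ka]. It is a $*$-direct image along $\mathbb P^1\setminus\infty$, and also a $!$-direct image along $\mathbb P^1\setminus0$. By Artin vanishing it is t-exact, so $\Phi_{\mathbb A^N}[N]$ is perverse. By properness, $\Phi_{\mathbb A^N}$ is the direct image of $\Phi_{\mathcal X}$. It remains to show that $\Phi_{\mathcal X}=\mathcal K$ over a neighbourhood of $z^0$.

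On $\mathcal U$, the function $1/g$ is regular and vanishes exactly on the boundary. Hence $\Phi_{\mathcal X}|_{\mathcal U}=Rj_*\mathcal L$.

At a point $x\notin\mathcal U$, the stalk is that of $Rj_{\infty*}\mathcal G_{\mathcal X}$ at $(x,\infty)$. It vanishes if no polar divisor of $g$ contains $x$. Otherwise $g$, which is a monomial in the local coordinates, has a zero of order $a$ along some $\sigma=0$ and a pole of order $a'$ along some $\sigma'=0$.

The $\mathbb G_m$-action of weights $(\ell a',\ell a)$ on $(\sigma,\sigma')$ preserves $g$ and the local model. Let $i$ be the inclusion of $\sigma=\sigma'=0$ and $\pi$ the projection onto it. The contraction principle [Br, Lemma 6] says that $i^*=R\pi_*$ on equivariant complexes. Hence
$$i^*Rj_{\infty*}\mathcal G=R\pi_*Rj_{\infty*}\mathcal G=Rj_{\infty*}R\pi_*\mathcal G=Rj_{\infty*}i^*\mathcal G=0.\qquad∎$$

**Lemma 10.** *$\mathcal P$ has weights at most $c_2=2(m+1)|\Sigma|$.*

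*Proof.* Extend scalars to $\mathbb F_Q$. Stratify $\mathrm{Div}_\beta$ by the multiplicities $\gamma_t$ at the punctures, so that a stratum has codimension $\sum|\gamma_t|$. By Lemmas 6 and 8, the trace of $\mathcal P$ at an $\mathbb F_{Q'}$-point of a stratum is at most $Q'^{(\mathrm{codim}+c_2)/2}$.

Let $w$ be the top weight of the perverse sheaf $\mathcal P[N]$. Take a general closed point $x$ on a component, of dimension $\delta$, of the support of $\mathrm{gr}^W_w\mathcal P[N]$. The stratum of $x$ has codimension at most $N-\delta$.

At $x$, the top graded piece is nonzero, lies in degree $-\delta$, and has eigenvalues of weight $w-\delta$. The lower pieces lie in degrees at most $-\delta$ by perversity, so their eigenvalues have weight at most $w-1-\delta$. The top eigenvalues therefore cannot cancel in the traces of all powers of Frobenius. This gives $w-\delta\le N-\delta+c_2$. ∎

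## 5. Vanishing of cohomology

**Proposition 11.** *$H^j(\overline{\mathcal X},\mathcal K)^{S_\beta}=0$ for $j>N+\nu(\beta)/2+2^m|J|$.*

This implies Proposition 7. Indeed, by Lemma 10 and Deligne's theorem, the eigenvalues in (3.2) then have weight at most $\frac32\nu(\beta)+\sum_i\beta_i+O(1)$.

*Proof.* **Step 1: reduction to $\mathbb C$.** Perform the construction over the scheme of all configurations of $|\Sigma|$ distinct points of $\mathbb A^1$ over the Witt vectors $W(\overline{\mathbb F})$. By the local model, $\mathcal K$ commutes with base change. Its cohomology sheaves are lisse on the strata given by the levels and all coincidences of points.

These strata are products of configuration spaces in $\mathbb A^1\setminus\Sigma$ and in $\mathbb G_m$ modulo scaling. Moduli of stable pointed rational curves compactify them with relative normal crossings boundary. The sheaves are tame, since the generic characteristic is zero.

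Tame specialization [SGA4½, Th. finitude, Appendice] shows that the cohomology is lisse on the connected base and commutes with base change. So we may work over $\mathbb C$ and **place the punctures wherever we like**.

**Step 2: a function on $Y$.** Call $\mathbf 1_c+\mathbf 1_S$ *exceptional* if $o_S=1$. Call the other vectors $\mathbf 1_c+\mathbf 1_S$, and the vectors $\mathbf 1_i$, *ordinary*. Below, $\gamma$ ranges over these vectors and the nonzero vectors $\gamma\le\beta$.

Identify $\mathbb P^1(\mathbb C)$ with the unit sphere in $\mathbb R^3$. Assign a generic linear function to each colour, and extend additively to $\gamma\mapsto f_\gamma$. Each $f_\gamma$ has just two critical points, a maximum $p_\gamma$ and its antipode. These points are finite, and they are distinct for non-proportional $\gamma$.

For each ordinary $B$, put at $p_B$ a puncture with $\theta_t(B)\ge0$. Use the label $(c,S)$ for $\mathbf 1_c+\mathbf 1_S$, and a second puncture with label $(c,\{i\})$ for $\mathbf 1_i$. Put the remaining punctures in general position.

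For each exceptional $B=\mathbf 1_c+\mathbf 1_S$, take a holomorphic coordinate $z$ centred at $p_B$. Using a cutoff, replace $f_B$ by its quadratic Taylor polynomial and each $f_i$, $i\in S$, by its linear one, adjusting $f_c$ accordingly. Near $p_B$ we then have, up to constants,
$$f_B=-c_0|z|^2,\qquad f_i=-\operatorname{Re}(\xi_iz)\quad(i\in S),\qquad c_0>0,\ \xi_i\ne0.\tag{5.1}$$
The change is $C^2$-small for $f_B$ and $C^1$-small for every $f_\gamma$, so no critical points change.

For $t\in\Sigma\cup\{\infty\}$, let $g_t$ be supported in a small disc about $t$, smooth off $t$, and equal to $-\log|z|$ near $t$ in a centred stereographic coordinate. Put $\tilde\theta_\infty(\gamma)=-|\gamma|$. For small $\epsilon>0$ define
$$h_\gamma=f_\gamma+\epsilon\sum_t\tilde\theta_t(\gamma)g_t,\qquad h(z_1,\dots,z_N)=\sum_ah_{\{a\}}(z_a).$$

Near $t\ne p_\gamma$, a critical point of $h_\gamma$ lies at distance $\asymp\epsilon$ from $t$. There the harmonic term has Hessian eigenvalues of opposite signs and size $\asymp1/\epsilon$, so the point is a nondegenerate saddle. If $p_\gamma$ is a puncture, then $h_\gamma$ decreases strictly along rays out of it and has no critical point nearby. Thus:

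> $(*)$ Each $h_\gamma$ has finitely many critical points, all nondegenerate. Its only possible local maximum is $p_\gamma$. If $\gamma$ is ordinary, it has no local maximum.

**Step 3: Morse theory.** Stratify $Y$ by the diagonals. A stratum partitions $[N]$ into *blocks*. A block is either the set of all points at the position of some conductor point, or a single Dirichlet point. A point of $Y$ is critical for $h$ on its stratum exactly when every block $A$ lies at a critical point of $h_A$. So there are finitely many critical points.

Near the boundary of $\overline{\mathcal X}$,
$$h=-\epsilon\sum_{t,j}\tilde\theta_t(A_j)\log|\sigma_j|+\epsilon\sum_{z_a\text{ near }\infty}\log|1/z_a|+\text{smooth}.$$
For $h_0\in\mathbb R$, extend $\mathcal L|_{h>h_0}$ by zero to $Y$, and take its derived direct image on $\overline{\mathcal X}$. At boundary points in $\mathcal U$ this agrees with $\mathcal K$, because $h\to+\infty$ there. At the other boundary points it vanishes. Indeed, shrinking a $\sigma_j$ with $\tilde\theta_t(A_j)<0$, or shrinking all the small $1/z_a$ together, retracts a neighbourhood in $Y$ onto its part with $h\le h_0$. Letting $h_0\to-\infty$ gives
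$$H^*(\overline{\mathcal X},\mathcal K)=\varinjlim H^*(Y,\{h\le h_0\};\mathcal L).$$

Near each noncritical point of $\overline{\mathcal X}$ there is a smooth vector field, tangent to the boundary and to the diagonals, along which the derivative of $h$ has a positive lower bound. In $Y$, translate a noncritical block. On the boundary, use a scaling as above, with the appropriate sign. Patch these fields by a partition of unity. Since $\overline{\mathcal X}$ is compact, the resulting flow on $Y$ is complete. It preserves $\mathcal L$.

The usual deformation arguments [Ch, Ch. I, §§4–5], which need only such a flow, now apply with coefficients in $\mathcal L$. They give three facts about the critical groups
$$C(h,x)=H^*\big(\{h\le h(x)\},\{h\le h(x)\}\setminus\{x\};\mathcal L\big).$$

- $H^*(\overline{\mathcal X},\mathcal K)$ is built from them by equivariant long exact sequences.
- They satisfy the Künneth formula for sums of functions in separate variables.
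- After a small perturbation of $h$, the group $C(h,x)$ is built in the same way from the critical groups of the nearby critical points.

So it suffices to bound the degrees of the invariants of each $C(h,x)$ under the stabilizer of $x$.

**Step 4: exceptional maxima.** Let $B=\mathbf 1_c+\mathbf 1_S$ be exceptional. By criticality, the points of $x$ at $p_B$ have type $rB$ for some integer $r\ge0$. We claim that the invariants vanish if $r\ge2$. By Künneth we may assume that there are no other points.

Divide by the permutations of the Dirichlet points. As coordinates take the conductor points $z_1,\dots,z_r$ and the polynomials $R_i=D_i-F$ for $i\in S$, where $F=\prod(T-z_a)$. Let $R_i^{\rm top}$ be the coefficient of $T^{r-1}$. By (5.1), up to a constant,
$$h=\operatorname{Re}\sum_i\xi_iR_i^{\rm top}-c_0\sum_a|z_a|^2.$$
For $\varrho>0$, the contracting action $z\mapsto\varrho z$, $R_i\mapsto\varrho^{r+1}R_i(T/\varrho)$ preserves the sheaf and multiplies $h$ by $\varrho^2$. So the critical group is $H_c^*(\{h\le0\},\mathcal L)$.

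The sheaf vanishes unless the $z_a$ are distinct. Where they are distinct, use the coordinates $v_{ia}=\xi_iR_i(z_a)/F'(z_a)$. By Lagrange interpolation, $h\le0$ becomes
$$\operatorname{Re}\sum v_{ia}\le c_0\sum|z_a|^2.$$
The sheaf is the Kummer sheaf of $\operatorname{disc}(F)^{cs}$ times a nontrivial Kummer sheaf, extended by zero, in each $v_{ia}$.

By scaling $v$, the part with $\operatorname{Re}\sum v_{ia}>0$ is a product with a half-open interval, so it contributes nothing. The half-space $\operatorname{Re}\sum v_{ia}\le0$ contributes the critical group of $\operatorname{Re}\sum v_{ia}$ at $0$. This is a tensor product of $r|S|$ lines in degree $1$.

Hence the invariants are a shift of the compactly supported cohomology of the unordered configuration space of $r$ points in $\mathbb C$, with rank one coefficients. A half twist acts by $(-1)^{|S|}\zeta^{s}$, where $\zeta$ is a primitive $\ell$-th root of unity. This is $-1$, since $o_S=1$. So the cohomology is the sign-isotypic part of $H_c^*(\mathbb C^r)$, which vanishes for $r\ge2$.

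**Step 5: the remaining critical points.** Now suppose that $r\le1$ for every exceptional $B$. Near $x$, add to each $h_{\{a\}}$ a small generic linear function. Use the same function for Dirichlet points of the same colour, so that their permutations remain symmetries.

Let $A$ be a block containing a conductor point, and let $\emptyset\ne A'\subsetneq A$. The perturbations of $h_A$ and $h_{A'}$ are independent. By Sard's theorem the two functions have no common critical point. So all nearby critical points are nondegenerate in the sense of stratified Morse theory [GM]. Since $\mathcal L[N]$ is perverse, each critical group is concentrated in degree
$$N+\sum_{\text{blocks }A}(\operatorname{index}h_A-1).\tag{5.2}$$

Suppose that a block has exactly one conductor point and two Dirichlet points of the same colour. Its normal slice is a product of lines, one for each Dirichlet point, and each contributes a one-dimensional Morse group in degree $1$. Transposing the two points acts by $-1$. So this critical point contributes no invariants.

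Otherwise every block with at most one conductor point is ordinary or exceptional. By $(*)$, ordinary blocks contribute at most $0$ to (5.2). An exceptional block contributes $1$ only near $p_B$, which happens at most once for each $B$. Every other block has at least two conductor points and contributes at most $1$. So (5.2) is at most $N+\nu(\beta)/2+2^m|J|$. ∎

## 6. Proof of Theorem 1

By (3.1) and Lemma 6, $Z^\circ=\prod_P(Z_S*V)^{(P)}\mathcal T$. For a prime $P$ with label $(c,S)$ put $v_P=(Q\kappa\,(ux^S)^d)^{o_S}$. Define
$$\Delta'=\prod_P\big(1-(Qv_P)^\ell\big),\qquad\Omega=\prod_P\prod_i\big(1-(qx_i)^{d\ell}\big).$$
As a polynomial in $uy^S$, the factor of $\Delta'$ at $P$ has all its roots of modulus $q^{-1/2-1/o_S}$.

Exponents divisible by $\ell$ do not change the state. So Lemma 6 and (2.4) show that $\Omega\Delta'\prod_P(Z_S*V)^{(P)}$ is a finite matrix with small entries. By Proposition 7, each $\Omega\Delta'Z^\circ(\lambda)$ is small.

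Splitting off the part of a divisor supported on $\Sigma$ expresses $\mathcal M$ as a combination of the $Z^\circ(\lambda)$. The multipliers are power series independent of $e$. Hence $\Omega\Delta'\mathcal M$ is small.

Write $\Delta'\sum_{n\ge1}M_nu^n=\sum E_n'u^n$. Each $E'_n$ is a polynomial of degree at most $n$ in each $x_i$. Since $|\Omega|\ge1$ on the torus $|x_i|=q^{-e/2}$, Cauchy's inequality shows that $\sum E'_nu^n$ is small.

We now make this uniform in $n$, using a Betti number bound as in [BDPW]. The coefficients of $M_n$ are traces on the compactly supported cohomology of the sheaves with trace function $w$. By the comparison in Step 1 of §5, we may compute their Betti numbers over $\mathbb C$.

Project to the space of $n$ coloured conductor points. It is a cover of degree $|J|^n$ of the unordered configuration space, which has $2^{n-1}$ Fox–Neuwirth cells. Summed over all degrees of $D_1,\dots,D_m$, the fibre cohomology is a tensor product of $m$ exterior algebras on spaces of dimension $n-1$. So the total Betti number is at most $C^n$.

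For odd $e$, the Hasse–Davenport relation replaces $\kappa$ by $\kappa^e$. Thus, as a function of $e\equiv1\bmod2d$, each coefficient of $E_n'$ has the form $\sum_\alpha m_\alpha\alpha^e$. The sum of the $|m_\alpha|$ over all coefficients is $O(C^n)$.

By smallness, the terms with $|\alpha|>q^{3n/4+\sum n_i/2+c_1}$ sum to zero identically on this progression. In particular they sum to zero at $e=1$. Therefore
$$E_n'(y)\ll C^nq^{3n/4}\qquad(|y_i|=1).$$

On this torus, the reciprocal of the factors of $\Delta'$ with $o_S\ge4$ has coefficients $O(n^{O(1)}q^{3n/4})$. Since $C>1$, removing those factors preserves the bound. The resulting $E_n$ still has degree at most $n$ in each $y_i$, so the maximum principle gives the bound for all $y$. ∎

## 7. The residues

### 7.1 Proof of Theorem 2

If $q<C^{12}$, then $q^{5/6}<Cq^{3/4}$, and we remove the factors with $o_S=3$ in the same way. Let $\Delta$ be the remaining product. For $|y_i|=1$, its zeros lie inside a circle $|u|=r_0$ with $r_0<(Cq^{3/4})^{-1}$.

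Integrate $u^{-n-1}\sum_jE_ju^j/\Delta$ over this circle. The terms with $j\le n$ give zero, on moving the contour to infinity. The others give $O(C^nq^{3n/4})$. Hence
$$M_n(y)=\sum_SM_{n,S}(y)+O(C^nq^{3n/4}).$$
The sums over $o_S=2$ and over $o_S=3$ are integrals over the boundaries of disjoint annuli. So each is holomorphic near the torus. An annulus of width $\asymp1/n$ gives the stated bound for the second.

Fix $S$ and use the variables $U=uy^S$ and $y'$. Then $\sum E_ju^j$ is a power series in $(U,y')$, convergent for $|U|\le r_0$ and $|y_i'|<1+\epsilon$. So $(y^S)^{-n}M_{n,S}$ is meromorphic on this polydisc in $y'$. For small $y'$, the other factors of $\Delta$ have no zeros in $|U|\le r_0$.

Suppose that a sequence equals an exponential polynomial in $n$, with all frequencies of modulus greater than $1/r_0$, up to $O(r_0^{-n})$. That exponential polynomial is unique, and we call it the *principal part*. We have shown:

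> $(**)$ The Taylor coefficients in $y'$ of $(y^S)^{-n}M_{n,S}$ are the principal parts of those of
> $$(y^S)^{-n}M_n=\sum_{\chi\in\mathcal F(n)}(y^S)^{-n}X_S(\chi)\prod_iL(q^{-1/2}y_i',\chi^{b_i}).$$

The functional equation gives
$$X(y,\chi)=\varepsilon(\chi)\,y^n\,\Gamma_\chi(y)/\Gamma_\chi(1/y).\tag{7.1}$$
If $\chi_\infty=1$, then $\Gamma_\chi(y)=y^{-1}(1-q^{-1/2}y)$ and $\varepsilon(\chi)=q^{-n/2}G(\chi)$. Otherwise $\Gamma_\chi(y)=y^{-1/2}$ and $\varepsilon(\chi)=q^{(1-n)/2}G(\chi)/\tau(\chi_\infty)$.

Put $d_0=[\mathbb F':\mathbb F]$. For each orbit $O\in J/\langle q\rangle$, let $n_O$ be the degree of the corresponding part of $\mathfrak f$, and pick $c_O\in O$. By (2.1),
$$G(\chi)=\mu(\mathfrak f)\chi(\mathfrak f')\prod_O\big(-\tau(\omega_{\mathbb F'}^{c_O})\big)^{n_O/d_0}.$$

Let $o_S=2$. Then $\chi^s$ is the $s$-th power of the Jacobi symbol modulo $\mathfrak f$. By Pellet's formula, $(\mu(\mathfrak f)\chi(\mathfrak f'))^s$ depends only on $n\bmod4$. Also $\chi_\infty$ is periodic in the $n_O$. So $(y^S)^{-n}X_S(\chi)$ is a fixed finite combination, with coefficients holomorphic in $y'$, of functions
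$$\vartheta(\chi)=\prod_O\vartheta_O^{n_O},\qquad|\vartheta_O|=1.$$

For monic $N$, the series $\sum_\chi\vartheta(\chi)\chi(N)U^{\deg\mathfrak f}$ is an Euler product. Up to a factor converging absolutely for $|U|<q^{-1/2}$, it is a product over $O$ of Dirichlet $L$-functions of $\mathbb F'[T]$. These are polynomials unless $N$ is an $\ell$-th power. So only $\ell$-th powers contribute to the principal parts in $(**)$, and those terms make up $R_{n,S}$.

Their generating function is a combination of the products
$$\prod_P\Big(\mathcal D^{(0)}_{S,P}+U^{\deg P}\sum_{\chi_P}\vartheta(\chi_P)\Big)=\frac{H(U,y')}{\displaystyle\prod_{i\le j,\ \ell\mid b_i+b_j}(1-y_i'y_j')\ \prod_O\big(1-(q\vartheta_OU)^{d_0}\big)}.\tag{7.2}$$
Comparing Euler factors shows that $H$ converges absolutely for $|U|\le q^{-0.6}$ and $|y_i'|<1+\epsilon$. Hence, near the torus,
$$(R_{n,S}-M_{n,S})\prod(1-y'_iy'_j)\ll q^{0.7n}.$$

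The sum $\sum_{o_S=2}R_{n,S}$ is holomorphic near the torus, as in [CFKRS]. Indeed, on $y_i'y_j'=1$ the sets $S$ and $S\triangle\{i,j\}$ have the same $X_S$ and the same regular part of the Euler product, so their simple poles cancel. The maximum principle lets us divide by the fixed polar factors. This gives $\sum_{o_S=2}(R_{n,S}-M_{n,S})\ll q^{0.7n}$ on the torus. ∎

### 7.2 Proof of Corollary 3

If $J$ is a single orbit and $o_S=2$, then $X_S$ depends only on $n$. For $d_0\mid n$, the residues of (7.2) give
$$M_{n,S}=c_qq^nX_S\prod_P\big(1+\delta_P(\mathcal D^{(0)}_{S,P}-1)\big),\qquad c_q=\lim|\mathcal F(n)|/q^n.\tag{7.3}$$
For $\ell=2$ and odd $n$, the sum of these terms is the conjecture of [AK]. In this case $M_n(-y)=M_n(y)$ by quadratic twisting, so the symbols $(\mathfrak f/\cdot)$ and $(\cdot/\mathfrak f)$ give the same moment. This proves (a).

For (b) we use the following fact [CFKRS, §2.5]. Let $H$ be holomorphic near $1$, and symmetric in its first $p$ and in its last $p'$ variables. Then
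$$\sum_{|B|=p}\frac{H(w_B;w_{B^c})\prod_{j\in B}w_j^n}{\prod_{i\notin B,\,j\in B}(1-w_i/w_j)}$$
is holomorphic at $w=1$. Its value there is a polynomial in $n$, equal to
$$H(1)\,n^{pp'}\prod_{j=0}^{p-1}\frac{j!}{(j+p')!}+O\big(\sup|H|\,n^{pp'-1}\big).\tag{7.4}$$

Put $w_i=y_i^{a_i}$ and $B=\{i:b_i=-1\}$, so that $y_i'=w_i^{b_i}$. By (7.1), for each $\chi$ the recipe terms with a given $s$ have this shape, up to a factor independent of $S$. Here $(p,p')=(k+s,k-s)$, so only $s=0$ reaches degree $k^2$.

We have $\sup|H|\ll\prod_{P\mid\mathfrak f}(1+O(|P|^{-1/2}))$, which has bounded mean over the family. For $s=0$, the mean of the arithmetic factor at $w=1$ tends to the Euler product in (b). This follows by comparing (7.2) with the generating function of $|\mathcal F(n)|$. ∎

### 7.3 Proof of Theorem 4

Here $\chi_\infty=1$ and $\varepsilon(\chi)^6=1$, by (2.3) and [H, Lemmas 2.2 and 2.4]. For $\zeta^3=1$, put $t_P(j)=1$, $\zeta^{\deg P}|P|^{-1/3}$ or $0$ according as $j\equiv0$, $1$ or $2\bmod3$. For monic $N\in\mathbb F[T]$, let
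$$\mathcal H(N)=\sum_{\substack{F\in\mathbb F_{q^2}[T]\text{ monic}\\(F,N)=1}}\bar\chi_F(N)\,G(\chi_F)\,z^{\deg F},$$
where $\chi_F$ is the cubic residue symbol over $\mathbb F_{q^2}$.

We use the following results of [DFL22, §3], in the form given in [H, Lemmas 2.5 and 2.6]. The function $(1-q^8z^3)\mathcal H(N)$ is holomorphic for $|z|<q^{-4/3}$. It is $O(|N|^{3/2-\sigma+\epsilon})$ on $|z|=q^{-2\sigma}$ for $2/3<\sigma<3/2$. Its value at $z=q^{-8/3}\zeta^{-1}$ is
$$(1-q^{-2})(1+q^{1/3}\zeta^2)\prod_{P^j\|N}t_P(j)\prod_{\pi\mid N}(1+q^{-2\deg\pi})^{-1},$$
where $\pi$ runs over the primes of $\mathbb F_{q^2}[T]$.

By Möbius inversion [H, §3.2],
$$\sum_{n\text{ even}}(qz)^{n/2}\sum_{\chi\in\mathcal F(n)}\varepsilon(\chi)\bar\chi(N)=\sum_{(D,N)=1}\mu(D)(qz)^{\deg D}\mathcal H(ND).$$
The sum over $D$ converges for $\sigma>7/6$. Move the coefficient contour to $\sigma=6/5$, and sum the residues over $D$ as an Euler product. This gives
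$$\sum_{\chi\in\mathcal F(n)}\varepsilon(\chi)\bar\chi(N)=\frac{c_q}3q^{5n/6}\sum_{\zeta^3=1}\zeta^{n/2}(1+q^{1/3}\zeta^2)\prod_{P^j\|N}\delta_Pt_P(j)+O_N(q^{0.7n}),$$
where we used
$$c_q=\prod_{\deg P\text{ odd}}(1-|P|^{-2})\prod_{\deg P\text{ even}}(1-|P|^{-1})^2(1+2|P|^{-1}).$$

Insert this in $(**)$, replacing $\chi$ by $\bar\chi$ when $s\equiv-1\bmod6$. This proves the formula for $M_{n,S}$ for small $y'$.

Next remove from $\mathcal E_S(\zeta)$ the factors
$$\prod_{b_i\equiv-s\ (3)}(1-\zeta q^{1/6}y_i')^{-1}\prod_{b_i=1,\ b_j=-1}(1-y_i'y_j')^{-1}.$$
The remaining Euler factors are $1+O(|P|^{-5/4})$ for $|y'_i|<1+\epsilon$. So the formula continues to a neighbourhood of the torus.

Finally apply (7.4) to this formula and to (7.3). For the $2k$-th absolute moment, the terms with a given $s$ yield polynomials of degree at most $k^2-s^2$. The term $s=0$ gives $\deg P_k=k^2$. For $\zeta=1$, the terms $s=1$ and $s=-1$ have equal leading coefficients, each a positive multiple of $(1-q^{1/6})^{-(k+1)}$. Hence $\deg P_{k,1}=k^2-1$. ∎
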